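\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\<{\langle}
\def\>{\rangle}
\def\a{\alpha}
\def\b{\beta}
\def\dw{{\dot w}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CB}{\mathcal B}
\newcommand{\CO}{\mathcal O}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
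\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Steinberg's cross-sections and cusp singularities]{Steinberg's cross-sections in Kac--Moody groups and cusp singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Steinberg's cross-section, Kac--Moody group, cusp singularity}
\subjclass[2020]{20G44, 32S30, 20F55}

\begin{abstract}
We construct Steinberg cross-sections in Kac--Moody groups of indefinite type, for a class of Weyl group elements which we call contracting. We use them to extend the Grothendieck--Brieskorn theorem on subregular elements to cusp singularities, as envisaged by Slodowy. Every complete intersection cusp singularity is a subregular singularity of the zero fibre of an adjoint quotient. The fundamental characters, restricted to a cross-section, give its semiuniversal deformation, and the discriminant is the square of the Weyl--Kac denominator.
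\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background}
Let $G$ be a simply connected semisimple complex group of rank $r$, with Weyl group $W$ and opposite maximal unipotent subgroups $U$ and $U^-$. The fundamental characters define the adjoint quotient $\chi:G\to\BC^r$. To $w\in W$ one attaches the affine space
\[
S_w=(U\cap \dw U^-\dw^{-1})\,\dw
\]
of dimension $\ell(w)$. Steinberg \cite{St} proved that $\chi$ maps $S_w$ isomorphically onto $\BC^r$ if $w$ is a Coxeter element, that is, a product of all simple reflections taken once each. He and Lusztig \cite{HL}, Sevostyanov \cite{Se} and Malten \cite{M} found many more $w$ for which $S_w$, enlarged by a reductive factor if $w$ has fixed vectors, is transversal to the conjugacy classes. Nie, Tan and Yu \cite{NTY} traced this property to a convexity condition, which filters $U$ by the number of applications of $w$ that a root needs to change sign. (Their slices are the inverses of ours.)

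The classical purpose of a transversal slice is to exhibit the singularities of $\chi$. Suppose that $G$ is of type ADE and that $S$ is a slice at a subregular unipotent element, so $\dim S=r+2$. By a theorem conjectured by Grothendieck and proved by Brieskorn \cite{Br,Sl80}, $\chi|_S$ is the semiuniversal deformation of the simple surface singularity of the same type.

After the simple singularities come the simple elliptic and the cusp singularities. Looijenga \cite{L80,L81} described the base of their semiuniversal deformations, for small multiplicity, by the invariant theory of an infinite Weyl group. Slodowy \cite{Sl84,Sl85a,Sl85b} then set out to find the singularities themselves in the corresponding Kac--Moody groups, and constructed an adjoint quotient with values in Looijenga's space. For affine groups, Br\"uchert \cite{Bru} studied the characters and Steinberg's section. Helmke and Slodowy \cite{HS} completed the programme for simple elliptic singularities, using principal bundles on elliptic curves. For cusps the group is of indefinite type and this geometric model is not available. To our knowledge that case has remained open.

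\subsection{Main result}
This paper treats the case of cusps. A fibre of a flat map between manifolds is a complete intersection. By Karras \cite{Ka}, the cusp singularities which are complete intersections are
\begin{gather}
x_1x_2x_3=x_1^{p_1}+x_2^{p_2}+x_3^{p_3},\qquad \tfrac1{p_1}+\tfrac1{p_2}+\tfrac1{p_3}<1;\label{T3}\\
x_1x_3=x_2^{p_2}+x_4^{p_4},\quad x_2x_4=x_1^{p_1}+x_3^{p_3},\qquad p_j\ge2,\text{ not all equal to }2.\label{T4}
\end{gather}
We attach a Dynkin diagram to each of them. For each $j$ take a chain of vertices $(j,1),\dots,(j,p_j-1)$, called the $j$th arm. In case \eqref{T3}, join the three vertices $(j,1)$ to a new vertex $0$. In case \eqref{T4}, take two new adjacent vertices $0$ and $1$, join $(1,1)$ and $(3,1)$ to $0$, and join $(2,1)$ and $(4,1)$ to $1$. The rank is $r=\sum_jp_j-2$. Put $\pi_j=s_{(j,1)}\cdots s_{(j,p_j-1)}$ and, in the two cases respectively,
\begin{equation}\label{word}
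w=s_0\,\pi_3\,s_0\,\pi_1\,s_0\,\pi_2,\qquad\qquad w=s_1\,\pi_1\,s_0\,\pi_2\,s_1\,\pi_3\,s_0\,\pi_4 .
\end{equation}

In a Kac--Moody group the fundamental characters are defined on the conjugates of trace class elements (\S\ref{sub:adjoint}). Transversality and codimension refer to the Hilbert completion of the Lie algebra (\S\ref{sub:trans}). The square of the Weyl--Kac denominator $R$ is a power series in the fundamental characters (\S\ref{sub:ring}).

\begin{theorem}\label{thm:cusp}
Let $X$ be a complete intersection cusp singularity. Let $G$ be the simply connected Kac--Moody group of its diagram, and let $w$ be as in \eqref{word}.
\begin{enumerate}
\item The element $\dw$ lies in $\chi^{-1}(0)$ and is subregular, that is, its class has codimension $r+2=\dim S_w$. The space $S_w$ is transversal to this class.
\item The germ of $S_w\cap\chi^{-1}(0)$ at $\dw$ is isomorphic to $X$, and $\chi:(S_w,\dw)\to(\BC^r,0)$ is a semiuniversal deformation of $X$.
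\item The discriminant of this deformation is defined by $R^2$.
\end{enumerate}
\end{theorem}

Looijenga's work gives the base and the discriminant by a period map. Theorem \ref{thm:cusp} places the total space and the deformation map inside the group, and its proof does not use his results. It rests on a general construction of cross-sections, in which contracting elements (Definition \ref{def:contr}) take the place of convex elements.

\begin{theorem}\label{thm:general}
Let $G$ be a simply connected Kac--Moody group of rank $r$ whose Cartan matrix is indecomposable, symmetrizable, invertible and of indefinite type. Let $w\in W$ be contracting.
\begin{enumerate}
\item After conjugation by a fixed element of the maximal torus, a neighbourhood of $\dw$ in $S_w$ consists of trace class elements and is transversal to every class it meets. The class of $\dw$ has codimension $\ell(w)$.
\item The germ $\chi:(S_w,\dw)\to(\BC^r,0)$ is holomorphic and flat, with reduced zero fibre. The series $R^2$ vanishes on its critical values.
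\item Every Coxeter element is contracting, and for such an element this germ is an isomorphism.
\end{enumerate}
\end{theorem}

In Lorentzian type we also determine which conjugacy classes of $W$ contain a contracting element (Proposition \ref{prop:lorentz}).

The main difficulty in Theorem \ref{thm:cusp} is that the characters are infinite series on $S_w$ and no torus action makes them homogeneous. We write their monomials in terms of the gaps between equal letters of a reduced word. This produces several gradings for which only finitely many terms are of lowest degree, and these terms form the standard deformation of the cusp. The remaining terms are removed by the Newton filtration method of Arnold and Kouchnirenko \cite{Ko}. The first approximation to the zero fibre is a union of coordinate subspaces, as in Knutson's degenerations of Schubert cells \cite{Kn} and in the construction of Gross, Hacking and Keel \cite{GHK}.

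\subsection{Structure of the paper}
In \S\ref{sec:contr} we define contracting elements and prove convergence and transversality. In \S\ref{sec:gaps} we introduce gaps, prove flatness, and construct contracting elements. In \S\ref{sec:disc} we relate the critical values to the Weyl--Kac denominator, which completes the proof of Theorem \ref{thm:general}. In \S\ref{sec:cusp} we prove Theorem \ref{thm:cusp}.

\section{Contracting elements}\label{sec:contr}

\subsection{The adjoint quotient}\label{sub:adjoint}
Our reference for Kac--Moody algebras is \cite{K}. Let $A=(a_{ij})_{i,j\in I}$ be an indecomposable symmetrizable generalized Cartan matrix of indefinite type with $\det A\ne0$, and let $r=\sharp I$. Let $\fg=\fh\oplus\bigoplus_{\a\in\Phi}\fg_\a$ be the complex Kac--Moody algebra, with generators $e_i,f_i$, simple roots $\a_i$ and fundamental weights $\omega_i$. Thus $\dim\fh=r$ and $\<\a_j,\a_i^\vee\>=a_{ij}$.

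Let $G$ be the minimal simply connected Kac--Moody group. It is generated by copies $G_i$ of $\mathrm{SL}_2(\BC)$, and it acts on $\fg$ and on each integrable highest weight module $V_\lambda$. In $G_i$ we set
\[
\dot s_i=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad z_i(t)=\exp(te_i)\,\dot s_i=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.
\]

The contravariant Hermitian forms, for which $e_i$ is adjoint to $f_i$, are positive definite on $V_\lambda$ and on $\bigoplus_\a\fg_\a$ \cite[Theorem 11.7]{K}. Weight spaces are orthogonal, and the $\dot s_i$ are isometries. On $\fh$ we choose any inner product, and declare $\fh$ orthogonal to the root spaces. Let $\overline V_\lambda$ and $\overline\fg$ be the Hilbert completions. Every $g\in G$ has an adjoint $g^*\in G$ on $V_\lambda$.

We say that $g\in G$ is of \emph{trace class} if it extends to a trace class operator on $\overline V_{\omega_i}$ for all $i$. We then write $\chi_i(g)$ for the traces and put $\chi=(\chi_i)_{i\in I}$. The next lemma extends $\chi$ to all conjugates of trace class elements. For affine groups it is due to Br\"uchert \cite{Bru}.

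\begin{lemma}\label{lem:class}
If $g$ and $g'=bgb^{-1}$ are of trace class, where $b\in G$, then $\chi(g)=\chi(g')$.
\end{lemma}
\begin{proof}
Let $V=V_{\omega_i}$, and let $H\subseteq\overline V\oplus\overline V$ be the closure of the graph of $b:V\to V$. It is stable under the compact operator $g\oplus g'$. Since $b$ and $b^{-1}$ have adjoints defined on $V$, both projections $H\to\overline V$ are injective. They have dense image, and they commute with the Riesz projections at each nonzero eigenvalue. These projections have finite rank. Hence $g$ and $g'$ have the same nonzero eigenvalues with the same algebraic multiplicities. By Lidskii's theorem \cite[Chapter 3]{Si}, the trace is the sum of the eigenvalues.
\end{proof}

\subsection{Contracting elements}
For $w\in W$ put $N(w)=\Phi^+\cap w\Phi^-$. We call $w$ \emph{elliptic} if it fixes no nonzero vector of $\fh$.

\begin{definition}\label{def:contr}
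An elliptic element $w$ is \emph{contracting} if there is $h\in\fh_\BR$ such that
\begin{enumerate}
\item $\<\b,h\>>0$ for all $\b\in N(w)$;
\item $\eta:=w^{-1}h-h$ is strictly dominant.
\end{enumerate}
\end{definition}

This is the affineness criterion of Deligne and Lusztig \cite[Theorem 9.7]{DL}, with $q=1$ and one sign reversed. For the rest of this section we fix such $w$, $h$ and $\eta$.

\begin{lemma}\label{lem:orbit}
\begin{enumerate}
\item The roots in $N(w)$ lie in distinct $w$-orbits. For $\b\in N(w)$, the number $\<w^k\b,h\>$ tends to $+\infty$ at least linearly as $|k|\to\infty$.
\item On every other $w$-orbit in $\Phi$, the function $\<\cdot,h\>$ is unbounded below.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta=\min_i\<\a_i,\eta\>>0$. The difference $\<w\a,h\>-\<\a,h\>=\<\a,\eta\>$ is $\ge\delta$ for $\a\in\Phi^+$ and $\le-\delta$ for $\a\in\Phi^-$.

Let $\b\in N(w)$. Suppose that $\b,\dots,w^{k-1}\b$ are positive and $w^k\b$ is negative. Then $\<w^k\b,h\>>\<\b,h\>>0$, whereas $-w^k\b\in N(w)$. This is impossible. So no change of sign along an orbit follows a change from negative to positive. Replacing roots by their negatives, we see that an orbit changes sign at most once. This gives (1). An orbit which misses $N(w)$ is either eventually negative or always positive, which gives (2).
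\end{proof}

\subsection{The cross-section $S_w$}\label{sub:slice}
Fix a reduced word $w=s_{i_1}\cdots s_{i_\ell}$. The roots $\b_j=s_{i_1}\cdots s_{i_{j-1}}\a_{i_j}$ enumerate $N(w)$. They span a nilpotent subalgebra $\fu_w=\bigoplus_j\fg_{\b_j}$, with group $U_w$. The map
\[
t\longmapsto g(t)=z_{i_1}(t_1)\cdots z_{i_\ell}(t_\ell)
\]
identifies $\BC^\ell$ with $S_w=U_w\dw$, and $g(0)=\dw$. Write $g(t)=\sum_kt^kE_k$. The operator $E_k$ sends the weight $\mu$ to the weight $w\mu+\sum_jk_j\b_j$.

A \emph{grading} is a homomorphism from the group of Laurent monomials in $t_1,\dots,t_\ell$ to $\BR$. Let $\nu_h$ be the grading with $\nu_h(t_j)=\<\b_j,h\>$. For a weight $\lambda$ put $t^\lambda=\prod_jt_j^{\<\lambda,\a_{i_j}^\vee\>}$. We have $\lambda-w\lambda=\sum_j\<\lambda,\a_{i_j}^\vee\>\b_j$, and every $i\in I$ occurs in the word because $w$ is elliptic. Therefore
\begin{equation}\label{eq:neg}
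-\<\omega_i,\eta\>=\nu_h(t^{\omega_i})>0\qquad(i\in I).
\end{equation}

For an integrable module $M$ in category $\CO$, let $\pr_\mu$ be the projection to $M_\mu$, and define the formal trace
\[
\Tr_M=\sum_\mu\tr\bigl(\pr_\mu g(t)\mid M_\mu\bigr)\in\BC[[t]].
\]
The monomial $t^k$ can occur only in the summand with $\mu-w\mu=\sum_jk_j\b_j$. There is at most one such $\mu$, so the series is well defined. The summand of $\mu$ is homogeneous of $\nu_h$-degree $-\<\mu,\eta\>$. It follows that $\Tr$ is additive on direct sums and multiplicative on tensor products. By \eqref{eq:neg}, $\Tr_{V_{\omega_i}}$ has no constant term.

The \emph{level} of a weight $\mu$ of $V_\lambda$ is $\hgt(\lambda-\mu)$. The level of a weight $\a$ of $\fg$ is $|\hgt\a|$.

\begin{lemma}\label{lem:growth}
Let $M=V_\lambda$ or $M=\fg$, and fix $m\ge1$. There is a constant $K$ such that every product of at most $m$ elements $z_i(t)^{\pm1}$ with $|t|\le1$ has norm at most $K^{N+1}$ on the sum of the weight spaces of level $\le N$.
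\end{lemma}
\begin{proof}
Fix $i$. Apart from the finite dimensional summand $\fh\oplus\fg_{\a_i}\oplus\fg_{-\a_i}$ of $\fg$, the module $M$ is an orthogonal sum of irreducible $G_i$-modules $\mathrm{Sym}^L\BC^2$ spanned by weight vectors, on which $\mathrm{SU}_2$ acts unitarily. If such a summand contains a weight of level $\le N$, then one end of its $\a_i$-string is at most $N$ steps from this weight. Hence $L=O(N+1)$, and all weights of the summand have level $O(N+1)$. The norm of $z_i(t)^{\pm1}$ on $\mathrm{Sym}^L\BC^2$ is at most $2^L$. Now iterate.
\end{proof}

For $s>0$ put $\tau=\exp(sh)\in G$ and $S_w^\circ=\{g(t);\ |t_j|<e^{-s\nu_h(t_j)}\}$. The effect of $E_k$ on weights shows that
\begin{equation}\label{eq:conj}
\tau g(t)\tau^{-1}=g(t')\exp(s\eta),\qquad t_j'=e^{s\nu_h(t_j)}t_j .
\end{equation}

\begin{proposition}\label{prop:conv}
For large $s$, the set $\tau S_w^\circ\tau^{-1}$ consists of trace class elements. The function $\chi_i$ is holomorphic on $S^\circ_w$, with Taylor series $\Tr_{V_{\omega_i}}$. In particular $\chi(\dw)=0$.
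\end{proposition}
\begin{proof}
The part of level $N$ of $V_{\omega_i}$ has dimension at most $r^N$. By Lemma \ref{lem:growth}, the operator \eqref{eq:conj} has norm at most $K^{N+1}e^{-s\delta N}$ on it, where $\delta=\min_j\<\a_j,\eta\>$. If $rKe^{-s\delta}<1$, the trace norms of these pieces are summable, uniformly on $S_w^\circ$. The trace is then the sum of the traces of the diagonal blocks, which are not changed by conjugation by $\tau$.
\end{proof}

From now on we also write $\chi_i$ for the series $\Tr_{V_{\omega_i}}$.

\subsection{Transversality}\label{sub:trans}
For $g$ of trace class, let $\mathcal T_g$ be the closure of $(1-\Ad g)\fg$ in $\overline\fg$. This is the tangent space to the class of $g$, translated to the identity. We call its codimension the \emph{codimension of the class} at $g$. The translated tangent space of $\tau S_w\tau^{-1}$ is $\fu_w$ at every point. Statements about transversality and codimension along $S_w$ always refer to this trace class conjugate.

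\begin{proposition}\label{prop:trans}
For large $s$ and all $g\in\tau S^\circ_w\tau^{-1}$ we have $\fu_w+\mathcal T_g=\overline\fg$. For $g=\tau\dw\tau^{-1}$ the sum is direct.
\end{proposition}
\begin{proof}
By \eqref{eq:conj}, $g=u\dw\exp(s\eta)$, where $u=g(t')\dw^{-1}\in U_w$ and $|t_j'|<1$. As $\fu_w$ has finite dimension, $\fu_w+\mathcal T_g$ is closed. Let $\phi$ be a bounded linear form on $\fg$ which is $\Ad g$-invariant and vanishes on $\fu_w$. We must show that $\phi=0$.

Choose $\delta'>0$ with $\<\a,\eta\>\ge\delta'\hgt\a$ for $\a\in\Phi^+$, and $\<w^{-1}\a,\eta\>\ge\delta'\hgt\a$ for $\a\in\Phi^+\cap w\Phi^+$. Let $Y\in\fg$ be homogeneous of height $N$.

If $N=0$, then $\Ad(g)Y\in wY+\fu_w$, so $\phi(Y)=\phi(wY)$. Since $w$ is elliptic, $\phi$ vanishes on $\fh$.

If $N<0$, then $\phi(Y)=\phi(\Ad(g)Y)$ and Lemma \ref{lem:growth} give
\begin{equation}\label{eq:est}
|\phi(Y)|\le K^{|N|+1}e^{-s\delta'|N|}\,\|\phi\|\,\|Y\|.
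\end{equation}

If $N>0$, write $\Ad(u^{-1})Y=Y'+Z$, where $Y'\in\fu_w$ and $Z$ has its weights in $\Phi^+\cap w\Phi^+$. These weights have height $\ge N$, and $\|Z\|\le K^{N+1}\|Y\|$. Since $\Ad(u)Y'\in\fu_w$, we have
\[
\phi(Y)=\phi(\Ad(u)Z)=\phi\bigl(\Ad(\exp(-s\eta)\dw^{-1})Z\bigr).
\]
So \eqref{eq:est} holds again. Summing the squares over $N\ne0$, we get $\|\phi\|\le\frac12\|\phi\|$ for large $s$. Hence $\phi=0$.

Now let $g=\dw\exp(s\eta)$. By Lemma \ref{lem:orbit}(1), any linear form on $\fu_w$ extends to an $\Ad g$-invariant form $\phi$ supported on the orbits of the $\b_j$. Invariance implies that $\|\phi|_{\fg_\a}\|\,e^{s\<\a,h\>}$ is constant along each orbit. By the same lemma, $\phi$ is bounded. Hence $\fu_w\cap\mathcal T_g=0$.
\end{proof}

\section{Construction of contracting elements}\label{sec:gaps}

\subsection{Gaps}
Let $w=s_{i_1}\cdots s_{i_\ell}$ be a word in which every $i\in I$ occurs. We do not assume that it is reduced. Define $\b_j$, $t^\lambda$ and $\nu_h$ as before, and extend $i_j$ and $t_j$ periodically to all $j\in\BZ$.

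A \emph{gap} is a pair $\gamma=(a,a^+)$, where $1\le a\le\ell$ and $a^+$ is the first position after $a$ with $i_{a^+}=i_a$. Its \emph{colour} is $i_a$. It is \emph{outer} if $a^+>\ell$ and \emph{inner} otherwise. There are $\ell$ gaps, with one outer gap of each colour. Put
\[
y_\gamma=t_a^{-1}t_{a^+}^{-1}\prod_{a<j<a^+}t_j^{-\<\a_{i_a},\a_{i_j}^\vee\>}.
\]

A \emph{loop} is a sequence of weights $(\mu_j)_{j\in\BZ/\ell}$ with $\mu_{j-1}-\mu_j\in\BZ\a_{i_j}$. We can write
\[
\mu_{j-1}=s_{i_j}\mu_j+k_j\a_{i_j},\qquad k_j=\tfrac12\<\mu_{j-1}+\mu_j,\a_{i_j}^\vee\>,
\]
and then $\mu_0-w\mu_0=\sum_jk_j\b_j$. We call $t^k$ the monomial of the loop. Suppose that $\lambda-\mu_0$ lies in the root lattice. For a gap $\gamma=(a,a^+)$, the coefficient of $\a_{i_a}$ in $\lambda-\mu_j$ is the same for all $a\le j<a^+$. We call it the \emph{depth} $d_\gamma$. The formula for $k_j$ gives
\begin{equation}\label{eq:loop}
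t^k=t^\lambda\prod_\gamma y_\gamma^{d_\gamma}.
\end{equation}

\begin{lemma}\label{lem:gaps}
\begin{enumerate}
\item The map $h\mapsto\nu_h$ is a bijection from $\fh_\BR$ onto the space of gradings which vanish on $y_\gamma$ for all inner gaps $\gamma$. If $\gamma$ is the outer gap of colour $i$, then $\nu_h(y_\gamma)=\<\a_i,w^{-1}h-h\>$.
\item The element $w$ is elliptic if and only if no nonzero grading vanishes on all $y_\gamma$.
\item Suppose that $w$ is elliptic, and that some grading is positive on all $t_j$, zero on $y_\gamma$ for inner $\gamma$, and nonnegative on $y_\gamma$ for outer $\gamma$. Then the word is reduced and $w$ is contracting.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\lambda=0$ and the loop of depth $1$ on $\gamma$ and depth $0$ elsewhere. Then $\nu_h(y_\gamma)=-\<\mu_0,w^{-1}h-h\>$. Here $\mu_0=0$ if $\gamma$ is inner, and $\mu_0=-\a_i$ if $\gamma$ is outer of colour $i$. A grading which vanishes on the inner gaps is determined by its values on $t_j$ for the $r$ positions $j$ where a letter first occurs. The corresponding $\b_j$ form a basis of $\fh^*$, by triangularity. This proves (1), and (2) follows.

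In (3), write the grading as $\nu_h$. Then $w^{-1}h-h$ is dominant. Since $w^{-1}-1$ is invertible, a small change of $h$ makes it strictly dominant and keeps all $\<\b_j,h\>$ positive. A word which is not reduced has $\b_j=-\b_k$ for some $j,k$, which is excluded by this positivity.
\end{proof}

\subsection{Flatness}
Let $w$ be contracting and the word reduced. Insert the weight projections between the factors of $g(t)$. This writes $\Tr_{V_\lambda}$ as a sum over the loops of weights of $V_\lambda$ with all $k_j\ge0$. Each loop contributes a scalar multiple of its monomial, and all its depths are nonnegative. If a vector of weight $\mu$ is killed by $e_i$, the diagonal coefficient of $z_i(t)$ on it is $t^{\<\mu,\a_i^\vee\>}$. In particular the constant loop $\lambda$ contributes $t^\lambda$.

\begin{proposition}\label{prop:flat}
The germ $\chi:(S_w,\dw)\to(\BC^r,0)$ is flat, and its zero fibre is reduced. If $\ell(w)=r$, it is an isomorphism.
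\end{proposition}
\begin{proof}
The grading $\nu_h$ is positive on the $t_j$ and nonnegative on the $y_\gamma$. By Lemma \ref{lem:gaps}(2), some grading equals $1$ on all $y_\gamma$. So there is a rational grading which is positive on all $t_j$ and all $y_\gamma$. By \eqref{eq:loop}, the lowest term of $\chi_i$ for this grading is $t^{\omega_i}=\prod_{i_j=i}t_j$.

These $r$ monomials are squarefree and involve disjoint sets of variables. Hence the $\chi_i$ form a regular sequence, and the associated graded ring of $\BC[[t]]/(\chi_i)_{i}$ is the reduced ring $\BC[t]/(t^{\omega_i})_{i}$. If $\ell(w)=r$, this ring is $\BC$.
\end{proof}

\subsection{Existence}
\begin{corollary}\label{cor:cox}
Every Coxeter element is contracting.
\end{corollary}
\begin{proof}
Index the variables by $I$. All gaps are outer, and the gap of colour $i$ has $y_\gamma=\prod_jt_j^{-a_{ji}}$. Since $\det A\neq0$, the element is elliptic. Since ${}^tA$ is of indefinite type, there are $\nu_j>0$ with $\sum_j\nu_ja_{ji}<0$ for all $i$ \cite[Theorem 4.3]{K}. Apply Lemma \ref{lem:gaps}(3).
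\end{proof}

The next result is not needed later. Its proof adapts the eigenplane argument of \cite[\S2]{NTY} to hyperbolic rotations.

\begin{proposition}\label{prop:lorentz}
Suppose that the invariant form on $\fh_\BR$ has signature $(r-1,1)$. An elliptic element $w$ is conjugate to a contracting element if and only if it has no finite orbit on $\Phi$.
\end{proposition}
\begin{proof}
The condition is necessary by Lemma \ref{lem:orbit}. Assume that it holds. With $\nu_j$ as in the last proof, $\eta_0=-\sum_j\nu_j\a_j^\vee$ is strictly dominant and has negative norm. The group $W$ preserves the half of the negative cone containing $\eta_0$, and acts discretely on the associated hyperbolic space. In any orbit, a point closest to $\eta_0$ is dominant.

As $w$ fixes no vector, it is loxodromic. So the boundary of this half cone contains vectors $\xi_\pm$ with $w\xi_\pm=\theta^{\pm1}\xi_\pm$ and $\theta>1$. The form is positive definite on their orthogonal complement, so a root vanishing on both would have a finite orbit. After rescaling $\xi_\pm$ and conjugating $w$, we may therefore assume that $\eta=\xi_++\xi_-$ is strictly dominant.

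Put $h=(\xi_--\theta\xi_+)/(\theta-1)$, so that $w^{-1}h-h=\eta$. For $\b\in N(w)$ we have $\<\b,\eta\>>0>\<\b,w\eta\>$. This forces $\<\b,\xi_+\><0<\<\b,\xi_-\>$, and hence $\<\b,h\>>0$.
\end{proof}

\section{The discriminant}\label{sec:disc}

\subsection{The ring of characters}\label{sub:ring}
Let $w$, $h$, $\eta$ be as in Definition \ref{def:contr}. Give $e^\mu$ the degree $-\<\mu,\eta\>$. Then $\ch V_\lambda$ is $e^\lambda$ plus terms of higher degree, with finitely many terms below any bound. By \eqref{eq:neg}, only finitely many dominant weights have degree below a given bound. So the arbitrary sums $\sum_\lambda c_\lambda\ch V_\lambda$ over dominant $\lambda$ make sense. By complete reducibility \cite[Theorem 10.7]{K} and triangularity, they form the ring
\[
\CB=\BC[[X_i;\ i\in I]],\qquad X_i=\ch V_{\omega_i}.
\]
We regard $\CB$ as the completed local ring of $(\BC^r,0)$. The map $\ch V_\lambda\mapsto\Tr_{V_\lambda}$ is a continuous ring homomorphism $\CB\to\BC[[t]]$ by \S\ref{sub:slice}. It sends $X_i$ to $\chi_i$, so it is $\chi^*$.

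Let $\rho=\sum_i\omega_i$, and let
\[
R=e^\rho\prod_{\a\in\Phi^+}(1-e^{-\a})^{\dim\fg_\a}
\]
be the Weyl--Kac denominator. Write $X_i=\sum_\mu n_i(\mu)e^\mu$, and define
\[
\Gamma_{ij}=\sum_{\mu,\mu'}n_i(\mu)n_j(\mu')\,(\mu|\mu')\,e^{\mu+\mu'},\qquad
J=\det\Bigl(\sum_\mu n_i(\mu)\<\mu,\a_k^\vee\>e^\mu\Bigr)_{i,k}.
\]

\begin{lemma}\label{lem:gram}
The series $\Gamma_{ij}$ and $R^2$ lie in $\CB$, and $\det(\Gamma_{ij})$ is $R^2$ times a unit of $\CB$.
\end{lemma}
\begin{proof}
Let $(Y_a)$ and $(Y^a)$ be dual homogeneous bases of $\fg$. The operator $\Omega=\sum_aY_a\otimes Y^a$ on $V_{\omega_i}\otimes V_{\omega_j}$ is half the difference between the Casimir operator of the product and those of the factors. So it is a scalar on each isotypic component. Only the $Y_a\in\fh$ contribute to its trace on a weight space. Therefore $\Gamma_{ij}$ is the character of $V_{\omega_i}\otimes V_{\omega_j}$ weighted by $\Omega$, and lies in $\CB$.

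We have $\det(\Gamma_{ij})=\det\bigl((\omega_k|\omega_l)\bigr)J^2$. The series $J$ is $W$-anti-invariant and equals $e^\rho$ plus terms $e^\mu$ with $\mu<\rho$. It is thus a sum of alternating orbit sums of strictly dominant weights. By the Weyl--Kac formula \cite[Theorem 10.4]{K}, $J=R\sum_\lambda c_\lambda\ch V_\lambda$ with $c_0=1$. The last factor is a unit of $\CB$.
\end{proof}

\subsection{Critical values}
\begin{proposition}\label{prop:crit}
Let $\mathfrak p$ be a prime ideal of $\BC[[t]]$ containing the $r\times r$ minors of $(\partial\chi_i/\partial t_j)$. Then $\chi^*(R^2)\in\mathfrak p$.
\end{proposition}
\begin{proof}
For $Y\in\fg$ put
\[
\phi_i(Y)=\sum_\mu\tr\bigl(\pr_\mu Yg(t)\mid (V_{\omega_i})_\mu\bigr)\in\BC[[t]],
\]
and extend $\phi_i$ linearly over $\BC[t]$. If $Y$ has weight $\a$, the monomial $t^k$ occurs only for $\mu-w\mu=\a+\sum_jk_j\b_j$. So each coefficient is a single finite dimensional trace. This gives the following properties.

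(a) $\phi_i(\Ad(g(t))Y)=\phi_i(Y)$, by cyclicity of finite dimensional traces.

(b) If $Y\in\fg_\a$, every monomial of $\phi_i(Y)$ has $\nu_h$-degree $-\<\mu,\eta\>-\<\a,h\>>-\<\a,h\>$.

(c) $\partial\chi_i/\partial t_j=\phi_i(\partial_jg(t)\cdot g(t)^{-1})$. The elements $\partial_jg(t)\cdot g(t)^{-1}$ lie in $\fu_w\otimes\BC[t]$ and give a basis of $\fu_w$ at $t=0$.

(d) $\chi^*(\Gamma_{ij})=\sum_a\phi_i(Y_a)\phi_j(Y^a)$, with finitely many contributions to each coefficient. Indeed both sides are the formal trace of $\Omega\,g(t)$ on $V_{\omega_i}\otimes V_{\omega_j}$.

Let $D=\BC[[t]]/\mathfrak p$, with maximal ideal $\fm$. There are $c_i\in D$, not all zero, with $\sum_ic_i\,\partial\chi_i/\partial t_j=0$ in $D$ for all $j$. Put $\phi=\sum_ic_i\phi_i:\fg\to D$. By (c), $\phi$ vanishes on $\fu_w$.

Suppose that $\phi\ne0$, and let $N$ be maximal with $\phi(\fg)\subseteq\fm^N$. The induced map $\bar\phi:\fg\to\fm^N/\fm^{N+1}$ is $\Ad\dw$-invariant by (a). So it vanishes on $\fh$ and along the orbits of the $\b_j$. By (b) and Lemma \ref{lem:orbit}(2), it vanishes along all other orbits. This contradicts the choice of $N$.

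Hence $\phi=0$. By (d), $\sum_ic_i\chi^*(\Gamma_{ij})=0$ in $D$ for all $j$. As $D$ is a domain, $\chi^*\det(\Gamma_{ij})\in\mathfrak p$. Apply Lemma \ref{lem:gram}.
\end{proof}

Theorem \ref{thm:general} now follows from Propositions \ref{prop:conv}, \ref{prop:trans}, \ref{prop:flat}, \ref{prop:crit} and Corollary \ref{cor:cox}.

\subsection{Irreducibility}
Consider the convex set of dominant $\zeta\in\fh_\BR$ with $\<\omega_i,\zeta\><0$ for all $i$. It contains $\eta$. For such $\zeta$, give $X_i$ the positive degree $-\<\omega_i,\zeta\>$, and let $\ini_\zeta F\in\BC[X]$ be the part of lowest degree of $F\in\CB$. If $\zeta$ is strictly dominant, the lowest part of $\ch V_{\omega_i}$ is $e^{\omega_i}$ and that of $R$ is $e^\rho$. Hence
\begin{equation}\label{eq:ini}
\ini_\zeta R^2=\prod_iX_i^2 .
\end{equation}

\begin{proposition}\label{prop:irred}
If the Dynkin diagram is a simply laced tree, then $R^2$ is irreducible in $\CB$.
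\end{proposition}
\begin{proof}
Let $R^2=FF'$. For strictly dominant $\zeta$, the form $\ini_\zeta F$ is a scalar multiple of a monomial $\prod_iX_i^{q_i}$, by \eqref{eq:ini}. The exponents are locally constant in $\zeta$, hence constant.

Let $i,j$ be adjacent. Subtracting positive multiples of $\a_i^\vee$ and $\a_j^\vee$ from $\eta$, we obtain $\zeta$ in our convex set such that $\<\a_k,\zeta\>=0$ exactly for $k=i,j$. The lowest parts of the $\ch V_{\omega_k}$ are now the corresponding characters of the Levi subalgebra of type $A_2$, which are algebraically independent. The lowest part of $R$ is $e^\rho(1-e^{-\a_i})(1-e^{-\a_j})(1-e^{-\a_i-\a_j})$. The formula for the discriminant of a cubic gives
\[
\ini_\zeta R^2=Q\prod_{k\ne i,j}X_k^2,\qquad Q=X_i^2X_j^2-4aX_j^3-4bX_i^3+18abX_iX_j-27a^2b^2 .
\]
Here $a$ and $b$ are the products of the $X_k$ over the other neighbours of $i$ and of $j$ respectively.

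The polynomial $Q$ is irreducible. Indeed, its term of top degree in $X_i,X_j$ has coefficient $1$, and for $a=b=1$ it is the irreducible discriminant of $z^3-X_iz^2+X_jz-1$. So, up to a scalar, $\ini_\zeta F$ is a monomial in the other variables times $1$ or $Q$. Moving $\zeta$ slightly into the open chamber gives $(q_i,q_j)=(0,0)$ or $(2,2)$. The diagram is connected, so all $q_i$ are $0$ or all are $2$. Thus $F$ or $F'$ is a unit.
\end{proof}

\section{Cusp singularities}\label{sec:cusp}

\subsection{The subregular elements}
We treat \eqref{T3} and \eqref{T4} together, with $n=3$ and $n=4$ respectively, and take $j\in\BZ/n$. Let $C$ be the set of \emph{central} vertices, so $C=\{0\}$ or $C=\{0,1\}$. Let $\bar j\in C$ be $0$ if $n=3$, and the parity of $j$ if $n=4$. Arm $j$ is attached to the vertex $j':=\overline{j+1}$. For $c\in C$ put
\[
m_c=\prod_{\bar j=c}x_j,\qquad f_c^0=m_c-\sum_{j'=c}x_j^{p_j},\qquad\sigma_c=\sum_{\bar j=c}\frac1{p_j}.
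\]
Then $X$ is defined by $f^0=(f_c^0)_{c\in C}$, and $\prod_c\sigma_c<1$. Eliminating the arms from the Cartan matrix gives
\[
\det A=\Bigl(\prod_c\sigma_c-1\Bigr)\prod_jp_j<0 .
\]
So $A$ is invertible and of indefinite type.

The word \eqref{word} has $r+2$ letters. Call the variables of its central letters $x_1,\dots,x_n$, from left to right, so that $x_j$ has colour $\bar j$. Call the variable of the letter $(j,k)$ $a_{j,k}$, and put $a_{j,0}=m_{j'}$ and $a_{j,p_j}=1$. There is one gap of each colour $(j,k)$. There are $n$ central gaps: the $j$th has colour $j'$, has the ends $x_{j-1}$ and $x_{j+1}$, and contains $\pi_j$. Their monomials are
\[
y_{j,k}=\frac{a_{j,k-1}a_{j,k+1}}{a_{j,k}^2},\qquad y_j=\frac{a_{j,1}x_j}{m_{j'}} .
\]

Since $\prod_c\sigma_c<1$, we can fix positive rational numbers $\kappa_c$ such that
\[
\epsilon_c:=\kappa_c-\sum_{\bar j=c}\frac{\kappa_{j'}}{p_j}>0\qquad(c\in C).
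\]
Put $\kappa_{(j,k)}=(1-k/p_j)\kappa_{j'}$. A \emph{selection} is a subset $\Sigma\subseteq\BZ/n$ containing exactly one $j$ with $\bar j=c$ for each $c\in C$. It defines a positive grading by
\[
\nu_\Sigma(a_{j,k})=\kappa_{(j,k)},\qquad
\nu_\Sigma(x_j)=\frac{\kappa_{j'}}{p_j}+\begin{cases}\epsilon_{\bar j}&j\in\Sigma,\\0&j\notin\Sigma.\end{cases}
\]
We have $\nu_\Sigma(m_c)=\kappa_c$, and so $\nu_\Sigma(t^{\omega_i})=\kappa_i$ for all $i\in I$. Moreover
\begin{equation}\label{eq:nuy}
\nu_\Sigma(y_{j,k})=0,\qquad \nu_\Sigma(y_j)=\epsilon_{\bar j}\ \text{ for }j\in\Sigma,\qquad\nu_\Sigma(y_j)=0\ \text{ for }j\notin\Sigma .
\end{equation}

\begin{lemma}\label{lem:subreg}
The element $w$ of \eqref{word} is contracting, of length $r+2$.
\end{lemma}
\begin{proof}
Suppose that a grading $\nu$ vanishes on all gap monomials. Then $\nu(a_{j,k})=(1-k/p_j)\nu(m_{j'})$ and $\nu(x_j)=\nu(m_{j'})/p_j$. Hence $\nu(m_c)=\sum_{\bar j=c}\nu(m_{j'})/p_j$ for all $c$. As $\prod_c\sigma_c\ne1$, we get $\nu=0$. So $w$ is elliptic by Lemma \ref{lem:gaps}(2).

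The outer central gaps form a selection $\Sigma$, namely $\{2\}$ for $n=3$ and $\{4,1\}$ for $n=4$. By \eqref{eq:nuy}, Lemma \ref{lem:gaps}(3) applies to $\nu_\Sigma$.
\end{proof}

\subsection{The lowest terms of the characters}
We write $O_{>\kappa}$ for a series all of whose monomials have $\nu_\Sigma$-degree $>\kappa$ for every selection $\Sigma$.

\begin{proposition}\label{prop:lowest}
On $S_w$ we have
\[
\chi_c=m_c-\sum_{j'=c}x_ja_{j,1}+O_{>\kappa_c},\qquad
\chi_{(j,k)}=a_{j,k}-x_ja_{j,k+1}+O_{>\kappa_{(j,k)}} .
\]
\end{proposition}
\begin{proof}
Consider a loop contributing to $\chi_i$. Let $d_j$ be its depth on the $j$th central gap and $d_{j,k}$ its depth on the gap of colour $(j,k)$. By \eqref{eq:loop} and \eqref{eq:nuy}, its monomial is $O_{>\kappa_i}$ unless $d_j=0$ for all $j$ in some selection $\Sigma$. Assume that this is the case.

The gaps in $\Sigma$ consist of one gap of each central colour, and for $n=4$ these two gaps overlap. So the loop passes through the weight
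\[
\mu=\omega_i-\sum_{j,k}d_{j,k}\a_{(j,k)} .
\]
This is a weight of the irreducible module of highest weight $\omega_i$ for the Levi subalgebra given by the arms. The monomial of the loop is $t^\mu\prod_jy_j^{d_j}$. Put $b_c=\<\mu,\a_c^\vee\>$. For $l\in\Sigma$, the exponent of $x_l$ is $b_{\bar l}-d_{l-1}-d_{l+1}$. As exponents are nonnegative, we get
\begin{equation}\label{eq:db}
\sum_{j'=c}d_j\le b_c\qquad(c\in C).
\end{equation}

Suppose that $i=c$ is central. The Levi module is one dimensional, so $\mu=\omega_c$. By \eqref{eq:db}, either all $d_j$ vanish, or exactly one is nonzero, with $d_j=1$ and $j'=c$. The monomials are $m_c$ and $m_cy_j=x_ja_{j,1}$.

Suppose that $i=(j,k)$. The Levi module is $\bigwedge^k\BC^{p_j}$, so $\mu$ corresponds to a subset $L\subseteq\{1,\dots,p_j\}$ with $k$ elements. We have $b_c=0$ for $c\neq j'$. Also $b_{j'}=0$ if $1\in L$, and $b_{j'}=1$ otherwise. The exponent of $a_{j,l}$ is $\<\mu,\a_{(j,l)}^\vee\>$, increased by $d_j$ if $l=1$. If $d_j=0$, then $\mu$ is dominant for the arm, so $L=\{1,\dots,k\}$. By \eqref{eq:db} the loop is then constant, with monomial $a_{j,k}$. If $d_j\ne0$, then \eqref{eq:db} shows that $d_j=1$, that $1\notin L$, and that the other central depths vanish. Nonnegativity of the exponents forces $L=\{2,\dots,k+1\}$. The monomial is
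\[
a_{j,k}\,y_{j,1}\cdots y_{j,k}\,y_j=x_ja_{j,k+1}.
\]

It remains to find the coefficients of the nonconstant loops. Each of them takes only the values $\mu$ and $\mu-\a_{j'}=s_{j'}\mu$. These weights lie in $W\omega_i$, so they have multiplicity one. At a step where the weight does not change, its pairing with the coroot is the nonnegative exponent of that variable. The weight vector is then killed by the raising operator, and the step has coefficient $1$. The two steps where the weight changes contribute $\dot s_{j'}^2=-1$.
\end{proof}

\subsection{A normal form}
Let $\CO=\BC[[x_1,\dots,x_n]]$, and let $(\be_c)$ be the standard basis of $\CO^C$. For a vector field $\vartheta$ and a matrix $\Lambda\in\mathrm{End}_\CO(\CO^C)$, put $\xi=(\vartheta,\Lambda)$ and $\xi\cdot f=\vartheta f+\Lambda f$. The vectors $\xi\cdot f$ form a submodule of $\CO^C$, with quotient $T^1(f)$.

Each selection $\Sigma$ grades $\CO^C$ by $\deg_\Sigma(M\be_c)=\nu_\Sigma(M)-\kappa_c$, for monomials $M$. It grades vector fields and matrices as operators. Define $\ord$ as the minimum of $\deg_\Sigma$ over all $\Sigma$ and all monomial terms. Then $\ord f^0=0$ and $\ord(\xi\cdot f)\ge\ord\xi+\ord f$. The possible orders form a discrete set which is bounded below. Put
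\[
\mathcal M=\{\be_c;\ c\in C\}\cup\{x_j^k\be_{j'};\ j\in\BZ/n,\ 1\le k<p_j\}.
\]
This set has $r$ elements. They have the negative orders $-\kappa_c$ and $-\kappa_{(j,k)}$.

\begin{lemma}\label{lem:graded}
Let $b=M\be_c$ be a monomial vector not in $\mathcal M$, and let $q=\ord b$. There is $\xi$ with $\ord\xi\ge q$ and $\ord(\xi\cdot f^0-b)>q$.
\end{lemma}
\begin{proof}
(a) Consider the $n+\sharp C$ vectors
\[
x_j\partial_jf^0=m_{\bar j}\be_{\bar j}-p_jx_j^{p_j}\be_{j'},\qquad f_c^0\be_c=m_c\be_c-\sum_{j'=c}x_j^{p_j}\be_c .
\]
They are combinations of the $n+\sharp C$ vectors $m_c\be_c$ and $x_j^{p_j}\be_{j'}$. The matrix of coefficients has determinant $\pm(1-\prod_c\sigma_c)\prod_jp_j=\pm\det A\ne0$. So each of the latter vectors equals $\xi\cdot f^0$, with $\xi$ of degree $0$ for every $\Sigma$. Multiplying by $M/m_c$ or by $x_j^{k-p_j}$ proves the lemma when $m_c$ divides $M$, and when $b=x_j^k\be_{j'}$ with $k\ge p_j$.

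(b) Suppose that $M$ is divisible by all the variables in $m_c$ except one, say $x_j$. Take the vector field $\vartheta=(Mx_j/m_c)\partial_j$. Then $\deg_\Sigma\vartheta=\deg_\Sigma b$ for all $\Sigma$, and
\[
\vartheta f^0=b-p_jb',\qquad b'=(M/m_c)\,x_j^{p_j}\be_{j'} .
\]
If $j\in\Sigma$, then $\deg_\Sigma b'=\deg_\Sigma b+p_j\epsilon_c>q$. If $j\notin\Sigma$, then $\deg_\Sigma b'=\deg_\Sigma b$. In that case $\Sigma$ contains some $l$ with $\bar l=c$ and $x_l\mid M$. Replacing $l$ by $j$ in $\Sigma$ strictly lowers the degree of $b$, so $\deg_\Sigma b>q$. Thus $\ord b'>q$.

(c) The only remaining case is that $n=4$, that $M$ contains no variable of $m_c$, and that $M=M'm_{c'}$ with $c'\ne c$. Let $\Lambda$ be the matrix whose only nonzero entry sends $\be_{c'}$ to $M'\be_c$. It has order $q$, and
\[
\Lambda f^0=b-\sum_{\bar l=c}M'x_l^{p_l}\be_c .
\]
The terms of the sum have order $\ge q$ and are covered by (b).
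\end{proof}

\begin{lemma}\label{lem:normal}
Let $f\in\CO^C$ satisfy $\ord(f-f^0)>0$.
\begin{enumerate}
\item We have $\CO/(f)\cong\CO/(f^0)$.
\item For each $b\in\mathcal M$ let $\tilde b$ be $\pm b$ plus terms of order $>\ord b$. Then the $\tilde b$ span $T^1(f)$ over $\BC$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $q=\ord(f-f^0)$. The finitely many terms of order $q$ in $f-f^0$ are not in $\mathcal M$, because $q>0$. By Lemma \ref{lem:graded}, there is $\xi=(\vartheta,\Lambda)$ of order $\ge q$ with $\ord(f-f^0-\xi\cdot f^0)>q$. Since $q>0$, both $1-\Lambda$ and the substitution $x\mapsto x-\vartheta(x)$ are invertible. Moreover
\[
(1-\Lambda)f(x-\vartheta(x))=f-\xi\cdot f^0+(\text{terms of order}\ge2q).
\]
This differs from $f^0$ by terms of order $>q$. Repeat the step. The orders tend to infinity, so the transformations converge.

(2) Lemma \ref{lem:graded} remains true with $f$ in place of $f^0$, since $\ord(\xi\cdot(f-f^0))>\ord\xi$. So the lowest terms of any vector can be cancelled by the $\tilde b$ and by some $\xi\cdot f$, with $\xi$ of at least the same order. Repeating this gives a convergent process, in which the $\tilde b$ are used in finitely many steps.
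\end{proof}

\subsection{Proof of Theorem \ref{thm:cusp}}
We use the following facts about a flat holomorphic germ $(\BC^{r+2},0)\to(\BC^r,0)$ whose zero fibre has an isolated singularity at $0$; see \cite[Chapters 2 and 6]{L84}. The critical locus is finite over the base, and its image, the discriminant, is a hypersurface. The germ is a versal deformation if its Kodaira--Spencer map is surjective, and is semiuniversal if that map is bijective. A versal deformation is the product of a semiuniversal one with a smooth germ. Finally, formally isomorphic analytic germs are isomorphic, by Artin approximation.

Part (1) follows from Lemma \ref{lem:subreg} and Theorem \ref{thm:general}.

\emph{Coordinates.} Put $u_{j,k}^0=a_{j,k}-x_ja_{j,k+1}$. Then
\[
a_{j,k}=u^0_{j,k}+x_ju^0_{j,k+1}+\dots+x_j^{p_j-k-1}u^0_{j,p_j-1}+x_j^{p_j-k}.
\]
So $(x,u^0)$ are coordinates. If we give $u_{j,k}^0$ the degree $\kappa_{(j,k)}$, this change of coordinates preserves the filtration defined by each $\nu_\Sigma$. Now put $u_{j,k}=\chi_{(j,k)}$. By Proposition \ref{prop:lowest}, $u_{j,k}=u^0_{j,k}+O_{>\kappa_{(j,k)}}$. Hence $(x,u)$ are holomorphic coordinates on $(S_w,\dw)$, and the inverse substitution has the same form. In these coordinates $\chi$ becomes $(x,u)\mapsto(F(x,u),u)$, where
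\begin{equation}\label{eq:F}
F_c(x,u)=m_c-\sum_{j'=c}\Bigl(x_j^{p_j}+\sum_{k=1}^{p_j-1}u_{j,k}x_j^k\Bigr)+O_{>\kappa_c}.
\end{equation}

\emph{The zero fibre and versality.} The zero fibre is defined by $f=F(x,0)$, and $\ord(f-f^0)>0$. By Lemma \ref{lem:normal}(1), it is isomorphic to $X$. The image of the Kodaira--Spencer map in $T^1(f)$ is spanned by the $\be_c$ and the vectors $(\partial F/\partial u_{j,k})(x,0)$. By \eqref{eq:F}, the latter is $-x_j^k\be_{j'}$ plus terms of order $>-\kappa_{(j,k)}$. By Lemma \ref{lem:normal}(2), the map is surjective. So the deformation is versal.

\emph{The discriminant.} Let $\Delta$ be a reduced equation of the discriminant. The local ring of the discriminant injects into that of the reduced critical locus, which is finite over it. Completion preserves this injection, and preserves reducedness. So Proposition \ref{prop:crit} shows that $\Delta$ divides $R^2$ in $\CB$. Now $\Delta$ is not a unit, and $R^2$ is irreducible by Proposition \ref{prop:irred}. Hence $\Delta\CB=R^2\CB$, which is part (3).

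\emph{Minimality.} Suppose that the deformation is not semiuniversal. Then it has a smooth factor of positive dimension. So there is a vector field $\vartheta$ on the base with $\vartheta(0)\neq0$ and $\vartheta(R^2)\in R^2\CB$. Grade $\CB$ by $\eta$. The lowest part $\vartheta_0$ of $\vartheta$ has negative degree, because $\vartheta(0)\ne0$. By \eqref{eq:ini}, $\vartheta_0(\prod_iX_i^2)=0$, that is, $\sum_i\vartheta_0(X_i)/X_i=0$. Then $X_i$ divides $\vartheta_0(X_i)$ for all $i$, so $\vartheta_0$ has nonnegative degree. This contradiction completes the proof of part (2). \qed

\begin{remark}
\begin{enumerate}
\item The series $\chi_i$ have integer coefficients, because the operators $E_k$ preserve the standard $\BZ$-form of $V_{\omega_i}$. In Lemmas \ref{lem:graded} and \ref{lem:normal} we divided only by $\det A$. So modulo any prime not dividing $\det A$, the map $\chi$ is a formally versal deformation of the singularity $f^0=0$. For $(p_1,p_2,p_3)=(2,3,7)$ the diagram is $E_{10}$ and $\det A=-1$, so no prime is excluded.
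\item Our statements concern a neighbourhood of $\dw$ in $S_w$. We have identified the discriminant, but we have not compared the coordinates $\chi_i$ on the base with Looijenga's period map.
\end{enumerate}
\end{remark}

\end{document}
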